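\documentclass{article}
\usepackage{fullpage,amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\zo}{\{0,1\}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Inf}{\mathrm{Inf}}
\newcommand{\rank}{\mathrm{rank}}
\newcommand{\Step}{\mathrm{Step}}
\newcommand{\Gen}{\mathrm{Gen}}

\title{Pseudorandomness for Read-$k$ Permutation Branching Programs\\
with Logarithmic Seed Length}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every constant $k$, we construct an explicit pseudorandom generator for
oblivious, constant-width permutation branching programs that read each input
bit up to $k$ times, in an arbitrary and unknown order. The seed length is
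$O(\log n)$, which is optimal, and the error can be any inverse polynomial in
$\log n$. For $k\ge2$, the best published seed length that we know of is
$n^{1/2+o(1)}$, due to Impagliazzo, Meka, and Zuckerman. For $k=1$, the result
closes the gap between ordered and unordered permutation programs left open by
Reingold, Steinke, and Vadhan.

The analysis rests on a structure theorem. In any such program, all but
$\mathrm{polylog}(1/\delta)$ of the variables have total influence at most
$\delta$, simultaneously for all product distributions whose marginals are
bounded away from $0$ and $1$. It follows that the Fourier mass at level $d$ is
at most $(2d)^{O(d)}$, however long the program is.
\end{abstract}

\section{Introduction}

How few random bits are needed to fool a computation with little memory? A
random function with an $O(\log n)$-bit seed produces $n$ bits that fool all
small branching programs, but no explicit construction is known to match it.
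Even for programs that read their input once from left to right, the benchmark
is the $O(\log^2 n)$ seed length of Nisan~\cite{Nisan}. The recently announced
proof that $\mathrm{L}=\mathrm{BPL}$~\cite{OpenAI} does not go through such a
generator (see~\cite{CDG}).

Nisan's generator and that of Impagliazzo, Nisan, and Wigderson~\cite{INW}
exploit a communication bottleneck: little information passes from the first
half of the input to the second. This requires knowing the order in which the
bits are read. Reingold, Steinke, and Vadhan~\cite{RSV} removed that requirement
for constant-width, read-once permutation programs. They bounded the Fourier
mass at each level independently of $n$, and combined this with the pseudorandom
restrictions of Gopalan et al.~\cite{GMRTV} to get seed length $O(\log^2 n)$.
They asked whether one can reach $O(\log n)$, as in the ordered case.

A program that may read its bits \emph{again} is a more serious challenge, since
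it need not have a bottleneck in any order. Reading the input twice, in two
different orders, is enough to compute functions of high communication
complexity across every balanced partition. We show that permutation programs of
this kind can still be fooled with the optimal seed length.

\subsection{Models of Space-Bounded Computation}

A branching program of \textbf{width} $w$ keeps a state in
$[w]=\{1,\dots,w\}$. At each step it reads an input bit and applies one of two
maps to the state. We use the following restrictions.
\begin{itemize}
\item In an \textbf{oblivious} program, the sequence of variables read does not
depend on the input. All our programs are oblivious. The generator does not know
this sequence.
\item In a \textbf{read-$k$} program, each variable occurs at most $k$ times in
the sequence. A read-once program is \textbf{ordered} if the sequence is
$1,2,\dots,n$.
\item In a \textbf{permutation} program, all the maps are permutations of $[w]$.
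\end{itemize}
Without a limit on the number of reads, width-$5$ permutation programs of
polynomial length compute all of $\mathrm{NC}^1$~\cite{Barrington}. Bounding
only the total length by $O(n)$ would not make the problem tractable, because a
program could spend all its reads on $O(\log n)$ variables. A logspace generator
with logarithmic seed for that class would show that $\mathrm{PSPACE}$ is not
contained in nonuniform $\mathrm{NC}^1$.

For ordered permutation programs of constant width and error $\eps$, Kouck\'y,
Nimbhorkar, and Pudl\'ak~\cite{KNP} obtained seed length
$O(\log n\cdot\log(1/\eps))$. The dependence on the width was improved
in~\cite{De,Steinke,CDG}. For read-once permutation programs in unknown order,
the polarizing random walks of Chattopadhyay, Hatami, Hosseini, and
Lovett~\cite{CHHL}, with the Fourier bounds of~\cite{RSV,LPV}, give
$O(\log n\cdot\log\log n)$ at constant error. Lee and Viola~\cite{LV} reached
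$O(\log n)$ for read-once products over $p$-groups and Dedekind groups. For
$2$-groups their result allows any number of reads, since such products are
polynomials of constant degree over $\F_2$.

For general groups and $k\ge2$, the published bounds that we know of are
polynomial in $n$. The generator of Impagliazzo, Meka, and Zuckerman~\cite{IMZ}
for arbitrary branching programs gives $n^{1/2+o(1)}$. When the reading sequence
is known, Gurjar and Volk~\cite{GV} obtain $\tilde O(n^{1-1/2^{k-1}})$ for
polynomial width, which Doron and Lang~\cite{DL} improved. None of these three
results needs the permutation property.

\subsection{Our Results and Techniques}

\begin{theorem}[Main Result]\label{thm:intro}
For all constants $k$, $w$, and $A$, there is an explicit pseudorandom generator
$\zo^{O(\log n)}\to\zo^n$ that fools oblivious, read-$k$, width-$w$ permutation
branching programs, in any order, with error $1/\log^A n$.
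\end{theorem}

For arbitrary error $\eps$, the seed length is
\[
O\!\left(\log n+\frac{\log n\cdot\log(1/\eps)}{\log\log n}
+\log^{C}(1/\eps)\right),
\]
where $C$ and the implied constant depend only on $k$ and $w$. Seed length
$\log n$ is necessary for any error below $1/2$, since some nontrivial parity
vanishes on any set of fewer than $n$ strings. The theorem covers, for example,
any function of a constant number of products over $A_5$, each taken in its own
order. It does not improve on Nisan's generator for general read-once programs,
as our proof uses the permutation property throughout.

The main step shows that few variables matter. Call a product distribution on
$\zo^n$ \textbf{$p$-balanced} if every bit takes each value with probability at
least $p$. The \textbf{$p$-influence} of a variable is the largest change in
acceptance probability caused by switching it from $0$ to $1$, over all
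$p$-balanced distributions of the other variables. The absolute value is taken
after averaging, so the variables of a long parity have tiny $p$-influence.

\begin{theorem}[Main Lemma]\label{thm:junta-intro}
For all constants $k$ and $w$ there is a constant $c$ with the following
property. For all $p,\delta\in(0,1/2]$, every read-$k$, width-$w$ permutation
program has a set of at most $(\log(1/\delta)/p)^c$ variables outside of which
the $p$-influences sum to at most $\delta$.
\end{theorem}

This gives a read-$k$ counterpart of the Fourier bound of~\cite{RSV}.

\begin{theorem}\label{thm:fourier}
If $F:\zo^n\to\zo$ is computed by a read-$k$, width-$w$ permutation program,
then for every $d\ge1$,
\[
\sum_{|S|=d}|\widehat F(S)|\le(2d)^{c'd},
\]
where $c'$ depends only on $k$ and $w$.
\end{theorem}

To prove the Main Lemma, we show that every large set of variables contains
\emph{one} variable of tiny influence. Any large set has a polynomially large
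subset that is read in a few monotone passes. Once the other variables $z$ are
fixed, the program on this subset is a read-once product over a larger group. In
a read-once product, a variable hardly matters if earlier blocks of variables
have already mixed over a subgroup that contains its effect.

The difficulty is that whether a block mixes depends on $z$. Two facts deal with
this. First, anything that a read-$k$ program can do, it does with probability
at least $p^{O(1)}$. So a block that mixes for some $z$ mixes for a noticeable
fraction of $z$. Second, each bit of $z$ affects at most $k$ blocks. By Finner's
inequality~\cite{Finner}, the blocks then behave almost as if they were
independent.

The generator is a walk in $[0,1]^n$ that moves towards a vertex of the cube. By
the Main Lemma, each step only has to fool tests on so few coordinates that a
single table, described by $O(\log n)$ bits, is good for all of them. Every step
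reuses this table and spends $O(\log\log n)$ fresh bits. The steps are long
enough that $O(\log n/\log\log n)$ of them suffice.

Several ingredients come from earlier work. Passing to a subset read in monotone
passes is due to Anderson et al.~\cite{AFSSV} and was also used in~\cite{GV}.
The first half of Lemma~\ref{lem:density} is a Ramsey-type lower bound for AND
in the style of Barrington and Straubing~\cite{BS}, and the second half is the
usual induction for the distance of Reed--Muller codes. Read-$k$ families of
events were studied by Gavinsky et al.~\cite{GLSS}. The walk is a variant of
that of~\cite{CHHL} with longer steps. Hashing to a small domain and taking a
union bound over all tests there is a standard device.

\subsection{Organization}

Section~\ref{sec:prelim} fixes notation. Section~\ref{sec:structure} finds the
monotone subsets and proves the lower bound on probabilities.
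Section~\ref{sec:influence} proves Theorems~\ref{thm:junta-intro}
and~\ref{thm:fourier}. Section~\ref{sec:step} analyses one step of the walk, and
Section~\ref{sec:prg} assembles the generator. Section~\ref{sec:further} lists
open problems.

\section{Preliminaries}\label{sec:prelim}

Logarithms are to base $2$.

\subsection{Branching Programs}

A \textbf{program} over a finite group $G$ is a function $f:\zo^n\to G$ given as
a product of \textbf{instructions},
\[
f(x)=g_1(x_{i_1})\,g_2(x_{i_2})\cdots g_L(x_{i_L}),\qquad g_\tau:\zo\to G.
\]
It is \textbf{read-$k$} if each $i\in[n]$ occurs at most $k$ times among
$i_1,\dots,i_L$. By appending identity instructions, we assume that each occurs
exactly $k$ times. A \textbf{test} is a function $F=\varphi\circ f$, where $f$
is a read-$k$ program over $G$ and $\varphi:G\to\zo$ is arbitrary. Read-$k$
permutation branching programs of width $w$ compute tests with $G=S_w$.

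From now on $G$ and $k$ are fixed, and implied constants may depend on them.
Fixing some variables of a test gives a test. We may view it as a test on all
$n$ variables. If some variable remains free, we may also view it as a test on
the free variables alone, by merging each constant instruction into a neighbour.

\subsection{Influences and Fourier Coefficients}

For $y\in[0,1]^n$, let $F(y)=\E[F(x)]$, where the $x_i$ are independent and
$\PP[x_i=1]=y_i$. This extension is multilinear and takes values in $[0,1]$. Let
$y^{i\to b}$ be $y$ with coordinate $i$ replaced by $b$. For $p\in(0,1/2]$,
define
\[
\Inf_i^p(F)=\max_{y\in[p,1-p]^n}\left|F(y^{i\to1})-F(y^{i\to0})\right|.
\]
Changing one coordinate at a time shows that, for $y,y'\in[p,1-p]^n$,
\begin{equation}\label{eq:hybrid}
|F(y)-F(y')|\le\sum_{i:\,y_i\ne y_i'}\Inf_i^p(F).
\end{equation}
In the same way, $|F(y)-F(y')|\le\sum_i|y_i-y_i'|$ for all $y,y'\in[0,1]^n$.

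For $S\subseteq[n]$, let $\chi_S(x)=(-1)^{\sum_{i\in S}x_i}$ and
$\widehat F(S)=\E[F(x)\chi_S(x)]$, where $x$ is uniform.

\subsection{Two Inequalities}

\begin{lemma}[Finner~\cite{Finner}]\label{lem:finner}
Let $Z_1,\dots,Z_t$ be nonnegative functions of a collection of independent
random bits. If each bit affects at most $k$ of the functions, then
$\E\prod_jZ_j\le\prod_j(\E Z_j^k)^{1/k}$.
\end{lemma}

\begin{lemma}[{see \cite[Lemma B.1]{RSV}}]\label{lem:tail}
Let $\ell$ be even, and let $Z$ be the average of $D$ random variables in
$[0,1]$ that are $\ell$-wise independent. Then
$\PP[|Z-\E Z|\ge\delta]\le(\ell^2/(4D\delta^2))^{\ell/2}$ for all
$\delta\in(0,1)$.
\end{lemma}

\section{The Structure of Read-$k$ Programs}\label{sec:structure}

We first find sets of variables on which a read-$k$ program is essentially
read-once.

\begin{definition}
A list $v_1,\dots,v_m$ of distinct variables is \textbf{aligned} if the
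instruction sequence can be cut into at most $k$ consecutive \textbf{passes},
and each pass into $m$ consecutive \textbf{pieces}, so that the following holds.
The pieces of each pass are numbered $1,\dots,m$, either from left to right or
from right to left, and $v_j$ is read only in pieces numbered $j$.
\end{definition}

The next lemma is a version of a result of Anderson et al.~\cite{AFSSV}. We
include a proof.

\begin{lemma}\label{lem:aligned}
In a read-$k$ program, every set $X$ of at least $(km)^{4^k}$ variables contains
an aligned list of length $m$.
\end{lemma}

\begin{proof}
Let $\tau_1(i)<\dots<\tau_k(i)$ be the times at which variable $i$ is read. List
$X$ in increasing order of $\tau_1$. We pass to a sublist $2(k-1)$ times, each
time keeping at least the square root of the current length.

For $e=2,\dots,k$, use the Erd\H{o}s--Szekeres theorem to make $\tau_e$ monotone
along the list. Next, among any $s$ intervals, either $\sqrt s$ are pairwise
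disjoint or $\sqrt s$ have a common point (by Dilworth's theorem). For
$e=1,\dots,k-1$, apply this to the intervals $[\tau_e(i),\tau_{e+1}(i)]$. Call
$e$ a \emph{break} if the intervals kept have a common point. The final list
$u_1,u_2,\dots$ has length at least $km$.

If $e$ is a break, then $\max_j\tau_e(u_j)<\min_j\tau_{e+1}(u_j)$. Cut the
instruction sequence between these two times. This gives at most $k$ passes.
Each pass contains exactly the reads numbered $e,e+1,\dots,e'$ of every $u_j$,
for some $e\le e'$ with no break among $e,\dots,e'-1$.

Fix a pass. For $e\le s<e'$, the intervals $[\tau_s(u_j),\tau_{s+1}(u_j)]$ are
pairwise disjoint, so $\tau_s$ and $\tau_{s+1}$ are monotone in the same
direction. Suppose that $\tau_e,\dots,\tau_{e'}$ increase along the list;
otherwise, read the list backwards. Then $\tau_{s+1}(u_j)<\tau_s(u_{j+1})$, and
hence
\[
\tau_{e'}(u_j)\le\tau_e(u_{j+e'-e})<\tau_e(u_{j+k}).
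\]
So, within the pass, every read of $u_j$ precedes every read of $u_{j+k}$.
Therefore $u_k,u_{2k},\dots,u_{mk}$ is aligned.
\end{proof}

Let $v_1,\dots,v_m$ be aligned in a read-$k$ program $f$ over a group $H$. Write
$b_j=x_{v_j}$, and let $z$ denote the other variables. Define
$A_j(b_j,z)\in H^k$ as follows. Its coordinate for a given pass is the product
of the instructions in piece $j$ of that pass, inverted if the pass is numbered
from right to left. Unused coordinates are the identity. The coordinate of
$A_1\cdots A_m$ for a pass is then the product of that pass, or its inverse. So
there is a fixed map $\Psi:H^k\to H$ with
\begin{equation}\label{eq:factor}
f(x)=\Psi\big(A_1(b_1,z)\,A_2(b_2,z)\cdots A_m(b_m,z)\big).
\end{equation}
Each instruction lies in one piece, so \emph{each bit of $z$ affects at most $k$
of the factors $A_j$}.

We now show that read-$k$ programs have no rare values.

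\begin{lemma}\label{lem:density}
Let $f$ be a read-$k$ program over a finite group $H$, and let
$r(H)=(k|H|^k)^{4^k}$. Under any $p$-balanced distribution, every value in the
image of $f$ has probability at least $p^{r(H)}$.
\end{lemma}

\begin{proof}
We first show that no subcube of dimension $r(H)$ meets a level set of $f$ in
exactly one point. Let $x$ be a point of such a subcube. By
Lemma~\ref{lem:aligned}, its free variables contain an aligned list of length
$m=|H|^k$. For $j=0,\dots,m$, flip the bits $v_1,\dots,v_j$ of $x$ and form the
product $A_1\cdots A_m$. Two indices $j<j'$ give the same element of $H^k$.
Cancelling the common prefix and suffix shows that $A_{j+1}\cdots A_{j'}$ is
unchanged when $v_{j+1},\dots,v_{j'}$ are all flipped. By~\eqref{eq:factor},
flipping just these bits of $x$ gives a second point of the subcube with the
same value of $f$.

It remains to prove the following claim. If a nonempty set $U\subseteq\zo^n$
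meets no $r$-dimensional subcube in exactly one point, then $r\ge1$ and
$\PP[U]\ge p^{r-1}$.

We have $r\ge1$ because a point of $U$ is a subcube of dimension $0$. For the
bound, use induction on $n$, the case $n=0$ being trivial. Split $U$ into
$U_0,U_1\subseteq\zo^{n-1}$ according to the last bit. If both are nonempty,
both satisfy the hypothesis with the same $r$, and we are done. If one is empty,
the other satisfies the hypothesis with $r-1$, so $\PP[U]\ge p\cdot p^{r-2}$.
\end{proof}

\section{Influences and Fourier Mass}\label{sec:influence}

Fix a test $F=\varphi\circ f$ and $p\in(0,1/2]$. Set
\[
\Gamma=G^k,\qquad q=|\Gamma|,\qquad r=r(\Gamma^q),\qquad
\theta=p^r,\qquad\gamma=\theta^2/k.
\]
By Lemma~\ref{lem:density}, under a $p$-balanced distribution, a read-$k$
program over $\Gamma^q$ or a subgroup of it takes each value in its image with
probability at least $\theta$. Note that $\theta\le1/2$.

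Let $v_1,\dots,v_m$ be aligned, with factors $A_j\in\Gamma$ as
in~\eqref{eq:factor}. Define
\[
P_j(z)=A_1(0,z)\cdots A_j(0,z),\qquad
h_j(z)=P_{j-1}(z)\,A_j(1,z)\,P_j(z)^{-1},
\]
with $P_0=1$. Then $P_{j-1}A_j(b_j,z)P_j^{-1}=h_j^{b_j}$ for both values of
$b_j$. So, for every interval $I=\{s,\dots,s'\}\subseteq[m]$,
\begin{equation}\label{eq:gauge}
\prod_{j\in I}h_j(z)^{b_j}=P_{s-1}(z)\,A_I(b,z)\,P_{s'}(z)^{-1},
\qquad\text{where } A_I(b,z)=\prod_{j\in I}A_j(b_j,z).
\end{equation}
Products are taken in increasing order of $j$.

Let $V_I(z)$ be the set of values of the left side of~\eqref{eq:gauge} as $b$
varies. It has the following properties.
\begin{itemize}
\item[(i)] If $j\in I$, then $h_j(z)\in V_I(z)$. If $I'\subseteq I$, then
$V_{I'}(z)\subseteq V_I(z)$.
\item[(ii)] If $I',I''\subseteq I$ and $I'$ lies entirely before $I''$, then
$V_{I'}(z)V_{I''}(z)\subseteq V_I(z)$.
\item[(iii)] $|V_I(z)|$ is the number of values of $A_I(\cdot,z)$. In
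particular, it depends only on the factors $A_j$ with $j\in I$.
\end{itemize}
Define $\rank(I)=\max_z|V_I(z)|$. This lies in $[q]$ and is monotone under
inclusion.

\begin{definition}
A position $j\in[m]$ is \textbf{$t$-shielded} if some interval $I\ni j$ contains
disjoint nonempty intervals $I_1,\dots,I_t$, all lying before $j$, each of the
same rank as $I$.
\end{definition}

\begin{lemma}\label{lem:exists}
If $m\ge(t+1)^q$, then some position is $t$-shielded.
\end{lemma}

\begin{proof}
We show by induction on $\nu\ge1$ that any interval $I$ of length at least
$(t+1)^\nu$ and rank at most $\nu$ contains a $t$-shielded position. Split $I$
into $t+1$ consecutive intervals, each of length at least $(t+1)^{\nu-1}$. If
the first $t$ have the same rank as $I$, every position in the last one is
$t$-shielded. Otherwise one of them has rank at most $\nu-1$. Then $\nu\ge2$,
and we apply the induction hypothesis to that interval.
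\end{proof}

Shielding makes no reference to a distribution on the input. This is why the
next lemma holds for all $p$-balanced distributions at once.

\begin{lemma}\label{lem:shield}
If $j$ is $t$-shielded, then $\Inf^p_{v_j}(F)\le2e^{-\gamma t}$.
\end{lemma}

\begin{proof}
Fix a $p$-balanced distribution. Let $I,I_1,\dots,I_t$ witness the shielding,
and let $\nu$ be their common rank. Call $I_s$ \emph{full} at $z$ if
$|V_{I_s}(z)|=\nu$. In that case $V_{I_s}(z)=V_I(z)$, by (i) and because
$|V_I(z)|\le\nu$. Let $\omega(z)$ be the number of full intervals.

\emph{Step 1: each $I_s$ is full with probability at least $\theta$.} By (iii),
there are $z^*$ and $b^1,\dots,b^\nu$ for which the elements
$A_{I_s}(b^l,z^*)$ are distinct. In each pass, the pieces numbered in $I_s$ form
one segment of the instruction sequence. Define a program in $z$ over
$G^{k\nu}\le\Gamma^q$, with the same reading sequence as $f$ and one coordinate
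for each pair of a pass and an index $l\in[\nu]$. That coordinate executes the
instructions in the segment of that pass, with $b$ fixed to $b^l$, and is idle
otherwise. This program is read-$k$, and its value determines every
$A_{I_s}(b^l,z)$. With probability at least $\theta$ it takes the same value as
at $z^*$, and then $I_s$ is full.

\emph{Step 2: given $z$, switching $b_j$ changes the acceptance probability by
at most $2(1-\theta)^{\omega(z)}$.} This is trivial if $\omega(z)\le1$, since
$\theta\le1/2$. So let $\omega(z)\ge2$ and $V=V_I(z)$. Applying (ii) to two full
intervals gives $VV\subseteq V$. As $\Gamma$ is finite, $V$ is a subgroup.

If $I_s$ is full, then $\prod_{l\in I_s}h_l^{b_l}$ is a read-once program over
$\Gamma$ with image $V$. It takes each value in $V$ with probability at least
$\theta$. So its law is a mixture in which the uniform distribution on $V$ has
weight $\theta$. Now
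\[
W=\prod_{l\in I,\ l<j}h_l^{b_l}
\]
is a product of independent $V$-valued factors, $\omega(z)$ of which have this
form. Such a product is uniform on $V$ as soon as one factor is. Hence the law
of $W$ is a mixture in which the uniform distribution on $V$ has weight
$1-(1-\theta)^{\omega(z)}$. Since $h_j\in V$, the statistical distance between
$W$ and $Wh_j$ is at most $(1-\theta)^{\omega(z)}$. By~\eqref{eq:factor}
and~\eqref{eq:gauge}, $F$ is a function of $Wh_j^{b_j}$ and of bits that are
independent of $W$. This proves Step~2.

\emph{Step 3: averaging over $z$.} Let $Z_s=1-\theta$ if $I_s$ is full, and
$Z_s=1$ otherwise. By Step~1, $\E Z_s^k\le\E Z_s\le1-\theta^2$. Each bit of $z$
affects at most $k$ of the factors $A_l$, and so, by (iii), at most $k$ of the
$Z_s$. Lemma~\ref{lem:finner} gives
\[
\E\left[2(1-\theta)^{\omega(z)}\right]=2\,\E\prod_{s=1}^tZ_s
\le2(1-\theta^2)^{t/k}\le2e^{-\gamma t}.\qedhere
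\]
\end{proof}

We can now count the influential variables. For integers $t\ge1$, let
\[
X_t=\{i\in[n]:\Inf_i^p(F)>2e^{-\gamma t}\}.
\]
These sets increase with $t$, and their union is the set of variables of nonzero
influence. Let $a=4^k(q+k)$.

\begin{lemma}\label{lem:count}
For every $t\ge1$, we have $|X_t|\le(t+1)^a$.
\end{lemma}

\begin{proof}
Otherwise $|X_t|\ge(k(t+1)^q)^{4^k}$, since $k\le(t+1)^k$. By
Lemma~\ref{lem:aligned}, $X_t$ contains an aligned list of length $(t+1)^q$. By
Lemmas~\ref{lem:exists} and~\ref{lem:shield}, some variable in this list has
influence at most $2e^{-\gamma t}$, a contradiction.
\end{proof}

Both structural theorems follow by summation. For $\beta\ge1$ and integers
$t_0\ge0$, we have
\begin{equation}\label{eq:sum}
\sum_{t\ge t_0}(t+2)^\beta\cdot2e^{-\gamma t}
\le\frac8\gamma\left(\frac{2\beta}\gamma\right)^{\beta}e^{-\gamma t_0/2}.
\end{equation}
Indeed, $\gamma\le1$ implies
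$(t+2)^\beta e^{-\gamma t/2}\le e^\gamma(2\beta/(e\gamma))^\beta
\le(2\beta/\gamma)^\beta$ and $1-e^{-\gamma/2}\ge\gamma/4$.

Here is the formal version of Theorem~\ref{thm:junta-intro}.

\begin{theorem}[Main Lemma]\label{thm:junta}
There is a constant $c=c(G,k)\ge1$ such that, for every test $F$ and all
$p,\delta\in(0,1/2]$, some $J\subseteq[n]$ satisfies
\[
|J|\le\left(\frac{\log(1/\delta)}p\right)^c
\qquad\text{and}\qquad\sum_{i\notin J}\Inf_i^p(F)\le\delta.
\]
\end{theorem}

\begin{proof}
Take $J=X_{t_0}$. A variable outside $J$ with nonzero influence lies in
$X_{t+1}\setminus X_t$ for some $t\ge t_0$. By Lemma~\ref{lem:count}, the sum of
these influences is at most the left side of~\eqref{eq:sum} with $\beta=a$. This
is at most $\delta$ for some positive integer
$t_0=O(\gamma^{-1}\log(1/(\gamma\delta)))$. Finally, $|J|\le(t_0+1)^a$ and
$1/\gamma=kp^{-2r}$. Since $\log(1/\delta)/p\ge2$, all constants can be absorbed
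into the exponent $c$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fourier}]
Take $p=1/(4d)$. For $x\in\zo^n$, let $y_l=p+(1-2p)x_l$. Then
\[
F(y^{i\to0})-F(y^{i\to1})
=2\sum_{S\ni i}\widehat F(S)(1-2p)^{|S|-1}\chi_{S\setminus\{i\}}(x).
\]
As a function of $x$, this is bounded by $\Inf_i^p(F)$ in absolute value, and so
are its Fourier coefficients. Since $(1-2p)^{d-1}\ge1/2$, we get
$|\widehat F(S)|\le\min_{i\in S}\Inf_i^p(F)$ whenever $|S|=d$.

If $|S|=d$ and $\widehat F(S)\ne0$, let $t\ge0$ be least such that
$S\subseteq X_{t+1}$. Then $|\widehat F(S)|\le2e^{-\gamma t}$. At most
$(t+2)^{ad}$ sets have a given $t$. By~\eqref{eq:sum}, the mass at level $d$ is
at most $(8/\gamma)(2ad/\gamma)^{ad}$, where $1/\gamma=k(4d)^{2r}$.
\end{proof}

\section{Pseudorandom Steps}\label{sec:step}

The generator starts at the centre of $[0,1]^n$ and moves towards $\zo^n$, while
nearly preserving the expectation of every test. In this section we define one
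step and then derandomize it. Fix $\delta\in(0,1/2]$ and a power of two
$M\ge128$. Let
\[
p=M^{-2},\qquad N=\left\lceil(M^2\log(1/\delta))^c\right\rceil,
\]
with $c$ as in Theorem~\ref{thm:junta}.

\subsection{A Truly Random Step}

For $y\in[0,1]$ and $u\in\Z_M=\{0,\dots,M-1\}$, define
\[
\kappa(y,u)=\min\{1,\max\{0,My-u\}\},\qquad
\Step(y,u)=\left(1-\frac1M\right)\kappa(y,u)+\frac yM.
\]
For most $u$, the map $\kappa$ rounds $y$ to a bit. The term $y/M$ retains the
small amount of noise that the Main Lemma needs. We have $\Step(y,u)\in[0,1]$
and the symmetry
\begin{equation}\label{eq:sym}
\Step(1-y,M-1-u)=1-\Step(y,u).
\end{equation}
On vectors, $\Step$ acts coordinatewise. We measure progress by
$\psi(y)=\sqrt{\min\{y,1-y\}}$.

\begin{lemma}\label{lem:polarize}
For every $y\in[0,1]$ and uniform $u\in\Z_M$,
\[
\E[\Step(y,u)]=y\qquad\text{and}\qquad
\E[\psi(\Step(y,u))]\le M^{-1/4}\psi(y).
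\]
\end{lemma}

\begin{proof}
The first claim holds because $\sum_u\kappa(y,u)=My$. For the second, we may
assume $y\le1/2$ by~\eqref{eq:sym}. Write $y'=\Step(y,u)$. There are three
cases.
\begin{itemize}
\item If $\kappa=0$, then $\psi(y')\le\sqrt{y/M}$.
\item If $\kappa=1$, then $\psi(y')\le1/\sqrt M$. This has probability at most
$y\le\sqrt y$.
\item If $0<\kappa<1$, then $y'\le My$, so $\psi(y')\le\sqrt{My}$. This has
probability at most $1/M$.
\end{itemize}
Hence $\E\psi(y')\le3\sqrt{y/M}\le M^{-1/4}\sqrt y$, as $M\ge81$.
\end{proof}

A \textbf{local test} on $\Z_M^n$ is a function
\[
u\mapsto F'\big(\pi_1(u_{i_1}),\dots,\pi_s(u_{i_s})\big),
\]
where $1\le s\le N$, the indices $i_1,\dots,i_s$ are distinct, the maps
$\pi_l:\Z_M\to\zo$ are arbitrary, and $F'$ is a test on $s$ variables.

\begin{lemma}\label{lem:local}
For every test $F$ and every $y\in[0,1]^n$, there is a convex combination of
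local tests that is within $\delta$ of $F(\Step(y,u))$ for all $u\in\Z_M^n$.
\end{lemma}

\begin{proof}
We first write each coordinate as
\[
\Step(y_i,u_i)=(1-\lambda_i)\,b_i+\lambda_i\,\mu_i(u_i),
\]
where $\lambda_i\in[0,1]$ and $b_i\in\zo$ do not depend on $u_i$, and
$\mu_i:\Z_M\to[p,1-p]$. If $y_i\in[1/M,1-1/M]$, take $\lambda_i=1$. If
$y_i<1/M$, take
\[
\lambda_i=My_i,\qquad b_i=0,\qquad
\mu_i(u_i)=(1-1/M)\cdot\mathbf 1[u_i=0]+M^{-2}.
\]
The case $y_i>1-1/M$ follows from~\eqref{eq:sym}.

Let $\rho$ be the random restriction that fixes $x_i=b_i$ with probability
$1-\lambda_i$, independently for each $i$. By multilinearity,
$F(\Step(y,u))=\E_\rho[F_\rho(\mu(u))]$. So it suffices to treat
$F_\rho(\mu(u))$ for a fixed $\rho$.

Apply Theorem~\ref{thm:junta} to the test $F_\rho$. This gives a set $J$ of size
at most $N$, which we may take to be nonempty. By~\eqref{eq:hybrid}, replacing
$\mu_i(u_i)$ by $1/2$ for all $i\notin J$ changes $F_\rho(\mu(u))$ by at most
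$\delta$. The resulting function of $u$ is the expectation of a random local
test. To sample this test, fix the variables outside $J$ uniformly at random.
Then, independently for each $i\in J$, choose a random map $\pi_i$ with
$\PP[\pi_i(v)=1]=\mu_i(v)$ for all $v\in\Z_M$.
\end{proof}

\subsection{Fooling Local Tests}

We hash the coordinates into $B$ buckets, and read their values from a random
row of a table with $D$ rows. Let $B$ be the least power of two that is at least
$N^2\lceil\log n\rceil/\delta$. A test on $s$ variables has $ks$ instructions,
so the number of local tests on $\Z_M^B$ is at most
\[
Q=N\,(B\,2^M)^N\,(N|G|^2)^{kN}\,2^{|G|}.
\]
Let $\ell$ be the least even integer that is at least $\log(Q/\delta)$. Let $D$
be the least power of two that is at least $\ell^2/\delta^2$.

The \textbf{table} is a random function $T:[D]\times\F_B\to\Z_M$ whose values
are uniform and $\ell N$-wise independent. To sample it, evaluate a random
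polynomial of degree less than $\ell N$ over $\F_{DBM}$ at $DB$ distinct points,
and keep $\log M$ bits of each value. This takes $\ell N\log(DBM)$ random bits.
Call $T$ \textbf{good} if, for every local test on $\Z_M^B$, its average over
the rows $T(\sigma,\cdot)$ is within $\delta$ of its uniform expectation.

\begin{lemma}\label{lem:good}
The table is good with probability at least $1-\delta$.
\end{lemma}

\begin{proof}
A local test reads at most $N$ entries of each row. So its values on the $D$
rows are $\ell$-wise independent and have the correct mean. By
Lemma~\ref{lem:tail}, its average is off by more than $\delta$ with probability
at most $2^{-\ell}\le\delta/Q$. Take a union bound.
\end{proof}

For $i\in[n]$, let $H_i$ be the polynomial over $\F_2$ whose coefficients are
the binary digits of $i-1$. A \textbf{sample from $T$} is the vector
$u\in\Z_M^n$ given by
\[
u_i=T\big(\sigma,H_i(\xi)\big)+v\pmod M,
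\]
where $\sigma\in[D]$, $\xi\in\F_B$, and $v\in\Z_M$ are uniform and independent.
A sample takes $\log(DBM)$ random bits. Because of $v$, each $u_i$ is uniform,
whatever the table.

\begin{lemma}\label{lem:onestep}
Let $u$ be a sample from a good table. For every test $F$ and every
$y\in[0,1]^n$,
\[
\big|\E[F(\Step(y,u))]-F(y)\big|\le4\delta.
\]
\end{lemma}

\begin{proof}
Consider a local test on coordinates $i_1,\dots,i_s$. Two distinct polynomials
$H_i$ agree on fewer than $\lceil\log n\rceil$ points. So, with probability at
least $1-\delta$, the values $H_{i_1}(\xi),\dots,H_{i_s}(\xi)$ are distinct. For
such $\xi$ and any $v$, the test becomes a local test of the row
$T(\sigma,\cdot)$, with the same uniform expectation. Since $T$ is good, $u$
fools every local test with error $2\delta$.

By Lemma~\ref{lem:local}, $u$ fools $F(\Step(y,\cdot))$ with error $4\delta$.
The expectation of this function on a uniform element of $\Z_M^n$ is $F(y)$, by
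multilinearity and Lemma~\ref{lem:polarize}.
\end{proof}

Lemma~\ref{lem:onestep} holds for \emph{every} $y$, including points that depend
on $T$. This is what lets all the steps share one table.

\section{The Pseudorandom Generator}\label{sec:prg}

Theorem~\ref{thm:intro} is the case $G=S_w$ and $\eps=1/\log^An$ of the
following.

\begin{theorem}[Main Result]\label{thm:main}
For every finite group $G$ and every $k$, there is a constant $C$ such that the
following holds. For all $n\ge4$ and $\eps\in(0,1/2]$, there is a generator
$\Gen:\zo^s\to\zo^n$ with
\[
s\le C\left(\log n+\frac{\log n\cdot\log(1/\eps)}{\log\log n}
+\log^C(1/\eps)\right)
\]
such that, for every read-$k$ program $f$ over $G$, the distributions
$f(\Gen(U_s))$ and $f(U_n)$ are within statistical distance $\eps$. Here $U_s$
and $U_n$ are uniform strings. The generator can be computed in space $O(s)$ and
time $\mathrm{poly}(n/\eps)$.
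\end{theorem}

\begin{quote}
\begin{center}\textbf{Algorithm for $\Gen$.}\end{center}
\begin{enumerate}
\item Let $M$ be the least power of two that is at least
$\max\{128,(\log n)^{1/(8c+2)}\}$. Set $R=\lceil4\log(2n/\eps)/\log M\rceil$ and
$\delta=\eps/(10R)$. Define $N,B,\ell,D$ as in Section~\ref{sec:step}.
\item Sample a table $T$.
\item Set $Y^0=(1/2,\dots,1/2)$.
\item For $j=1,\dots,R$, draw a fresh sample $u^j$ from $T$, and set
$Y^j=\Step(Y^{j-1},u^j)$.
\item Output $X\in\zo^n$, where $X_i=1$ if and only if $Y^R_i\ge1/2$.
\end{enumerate}
\end{quote}

We bound the error first and then the seed length.

\begin{lemma}\label{lem:error}
For every test $F$, we have $|\E F(X)-\E F(U_n)|\le\eps$.
\end{lemma}

\begin{proof}
We have $F(Y^0)=\E F(U_n)$. Given $T$, the sample $u^j$ is independent of
$Y^{j-1}$. So, if $T$ is good, each step changes the expectation of $F$ by at
most $4\delta$, by Lemma~\ref{lem:onestep}. With Lemma~\ref{lem:good}, this
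gives
\[
|\E F(Y^R)-\E F(U_n)|\le\delta+4R\delta\le\eps/2.
\]
Given $T$ and $Y^{j-1}$, each $u_i^j$ is uniform. Lemma~\ref{lem:polarize}
therefore gives $\E\psi(Y_i^R)\le M^{-R/4}\le\eps/(2n)$. Since
$|X_i-Y_i^R|\le\psi(Y_i^R)$,
\[
\E\big|F(X)-F(Y^R)\big|\le\sum_i\E\psi(Y_i^R)\le\eps/2.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The map $\varphi$ in a test is arbitrary, so Lemma~\ref{lem:error} bounds the
statistical distance.

For the seed length, let $\Lambda=\log(1/\eps)+\log\log n$. Since
$\log M=\Theta(\log\log n)$, we have $R=O(\log(n/\eps)/\log\log n)$ and
$\log(1/\delta)=O(\Lambda)$. It follows in turn that
\[
N=O(M^{2c}\Lambda^c),\qquad\log B=O(\Lambda),\qquad
\ell=O(NM\Lambda),\qquad\log D=O(\Lambda).
\]
The number of bits used by the $R$ samples is
\[
R\log(DBM)=O(R\Lambda)
=O\!\left(\log n+\frac{\log n\cdot\log(1/\eps)}{\log\log n}
+\log^2(1/\eps)\right).
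\]
The number of bits used by the table is
\[
\ell N\log(DBM)=O\big(M^{4c+1}\Lambda^{2c+2}\big)
=O\big(\sqrt{\log n}\cdot\Lambda^{2c+2}\big)
=O\big(\log n+\Lambda^{4c+4}\big),
\]
which is $O(\log n+\log^{4c+4}(1/\eps))$.

Each output bit can be computed separately. Computing $u_i^j$ takes two
polynomial evaluations over fields of size $2^{O(\Lambda)}$, and these fields
can be constructed by exhaustive search in space $O(\Lambda)$. The number
$Y_i^j$ is a multiple of $1/(2M^j)$, so it can be stored exactly in
$O(R\log M)=O(\log(n/\eps))$ bits. The bounds on space and time follow.
\end{proof}

\section{Further Work}\label{sec:further}

Our constants grow very quickly with $k$ and $w$, mostly because of
Lemma~\ref{lem:density}. It would be interesting to obtain polylogarithmic seed
length for $k$ as large as $\log\log n$.

For read-once programs, the Fourier mass at level $d$ is
$2^{O(d)}$~\cite{RSV,LPV}. We do not know whether Theorem~\ref{thm:fourier} can
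be improved to match. By~\cite{CHHL}, this would give seed length $O(\log^2n)$
at error $1/\mathrm{poly}(n)$, where Theorem~\ref{thm:main} gives only
$\mathrm{polylog}(n)$.

Finally, Lemma~\ref{lem:density} fails without the permutation property, as the
AND function shows. So does the Main Lemma, as the Tribes function shows. A
logarithmic seed for general constant-width programs will need a way to control
rare events, even when $k=1$.

\end{document}
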